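\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lip}{Lip}
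\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title[Singular integral equations with measurable coefficients]{Schauder estimates and Calder\'on--Zygmund dilations for singular integral equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Schauder estimate of every order $\alpha<1$ for singular integral equations with bounded measurable coefficients. It holds in one measurable frame, which depends on the equation but not on the solution and whose size is controlled by an $A_1$ weight. We deduce that every operator in the inverse-closed algebra generated by bounded functions and homogeneous singular integrals is, after a change of density, the compression of a Hilbert space valued Calder\'on--Zygmund operator. The same holds for the Riesz transform and the functional calculus of any complex elliptic operator in divergence form. We give applications to parabolic systems and to fractional divergence form equations.
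\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The gradient of a solution to an elliptic or parabolic system with bounded measurable coefficients is locally integrable to a power larger than two. This is the best known application of Gehring's lemma \cite{Ge}. Auscher, Bortz, Egert and Saari \cite{ABES1} extended the lemma to inequalities with non-local tails. That extension covers half-order time derivatives \cite{ABES2} and the fractional equation of Shieh and Spector \cite{SS}. The conclusions are of the type
\begin{equation}\label{intro1}
\Big(\fint_B|u|^{2+\eps}\Big)^{1/(2+\eps)}\lesssim\Big(\sum_{j\ge0}4^{-\beta j}\fint_{2^jB}|u|^2\Big)^{1/2},
\end{equation}
where $u$ stands for the relevant derivative. In the usual function spaces this is as far as one can go. The gain $\eps$ may be arbitrarily small \cite{Me}, solutions of systems may be unbounded \cite{DG}, and the associated operators are bounded on $L^p$ only for a limited range of exponents \cite{Au,HMM}.

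The purpose of this paper is to show that this loss of regularity can be factored out, for all solutions at once. We consider equations
\[
Lu:=T(Au)=g,
\]
where $T$ is a matrix of homogeneous singular integrals and $A$ is a bounded measurable matrix. Our only hypothesis is that $L$ is invertible on $L^2$. We construct a weight $w\in A_1$ and a measurable field of linear maps $\cE(x):\ell^2\to\CC^N$, called the \emph{frame}, with $\|\cE\|^2\lesssim w$. On any ball where $g$ is Lipschitz, the solution can be written as
\[
u(x)=\cE(x)c(x),\qquad c\in C^\alpha,
\]
and $c$ obeys a scale invariant Schauder estimate. This is Theorem \ref{thm:schauder}. It reduces \eqref{intro1} to the classical reverse H\"older inequality for the single weight $w$.

Our main result, Theorem \ref{thm:main}, is the corresponding statement for operators. Let $R$ be obtained from bounded multiplications and homogeneous singular integrals by sums, products and inversions in $L^2$. Then
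\begin{equation}\label{intro2}
R=w^{1/2}J^*\,S\,J\,w^{-1/2},
\end{equation}
where the $J(x):\CC^N\to\ell^2$ are isometries and $S$ is a Calder\'on--Zygmund operator on $L^2(w\,dx;\ell^2)$ with a H\"older continuous kernel. A typical example is $\nabla(\dv A\nabla)^{-1}\dv$ for an arbitrary elliptic system. The proof starts from the fact that, whatever the coefficients, the equation is approximately homogenized on all dyadic cubes outside a Carleson family, with correctors that need to be renewed only on that family (Section \ref{sec:corr}). Sections \ref{sec:schauder} and \ref{sec:dil} turn this into the two theorems. We then draw consequences (Section \ref{sec:cons}), extend \eqref{intro2} to Riesz transforms and functional calculi (Section \ref{sec:riesz}), and return to the equations that motivated \cite{ABES1} (Section \ref{sec:appl}).

Let us place these results in the literature. Factorizations of this kind are known where complex analysis is available. On the line there is the Wiener--Hopf factorization for measurable symbols \cite{Si}. In the plane, the measurable Riemann mapping theorem \cite{AB} writes each solution of a Beltrami equation as $h\circ f$ with $h$ holomorphic, so that $Df$ is a frame. See also \cite{KR} for planar equations whose coefficients depend on one variable. In higher dimensions the closest results assume a structure on the coefficients. They are due to Avellaneda and Lin \cite{AL1,AL2} in the periodic case and to \cite{AS,GNO} in the random case. Averaged bounds on Green's functions of general systems are in \cite{CGO}. Otherwise, the lack of kernel estimates has been met by a Calder\'on--Zygmund theory without kernels and with a limited range of exponents \cite{BK,Au,AM,BFP}. To our knowledge, neither of our two theorems was known even for real symmetric scalar equations in dimension three.

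We use several ideas from elsewhere. The decay of the excess by compactness is that of \cite{AL1}, and it relies on oscillating test functions \cite{MT}. The stopping times are modelled on corona decompositions \cite{DS} and local $T(b)$ theorems \cite{Ch,AHLMT}. Choosing scales by the pigeonhole principle is a familiar device, see for instance \cite{Ta,AS,Fe}. The weight comes from the algorithm of Rubio de Francia \cite{RdF}, and changes of density for positive operators were studied in \cite{We}. The main new ingredient is Proposition \ref{prop:corona}, which provides non-degenerate correctors without periodicity, stationarity or accretivity.

\section{Setting and main results}

To treat elliptic and parabolic problems together, we fix positive integers $a_1,\dots,a_n$ and equip $\RR^n$ with the dilations and the metric
\[
t\circ x=(t^{a_1}x_1,\dots,t^{a_n}x_n),\qquad d(x,y)=\max_i|2(x_i-y_i)|^{1/a_i}.
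\]
Balls are closed. A ball $B$ of radius $r$ has measure $r^D$, where $D=\sum a_i$, and $\sigma B$ is the concentric ball of radius $\sigma r$. The Lipschitz and H\"older seminorms $\Lip_B$ and $[\,\cdot\,]_{\alpha,B}$ refer to $d$. We write $\av f_B=\fint_Bf$. The uncentered maximal operator is $M$, and $M_sf=M(|f|^s)^{1/s}$. Infima and suprema of functions are essential ones. Operators act on matrix valued functions column by column.

A weight $w>0$ belongs to $A_1$ if $Mw\lesssim w$. In that case $dw=w\,dx$ is doubling and
\begin{equation}\label{eq:A1}
\av w_B\lesssim\inf_Bw\le\av w_{B'}\qquad\text{for balls }B'\subset B.
\end{equation}
We fix $0<\alpha<\beta<1$ throughout and define the tail
\[
a_u(B)=\Big(\sum_{j\ge0}4^{-\beta j}\fint_{2^jB}|u|^2\Big)^{1/2}.
\]

A \emph{singular integral} is a Fourier multiplier $T$ whose matrix symbol $m$ is smooth away from $0$ and satisfies $m(t\circ\xi)=m(\xi)$. Constant matrices are included. We use the classical properties of these operators \cite{FR,St}. They are bounded on $L^p$ for $1<p<\infty$, and they map compactly supported Lipschitz functions to H\"older functions of every order less than one. Away from the origin their convolution kernels are smooth and homogeneous of degree $-D$. Thus, if $B$ has radius $r$ and $v\in L^2$ vanishes on $\sigma B$ with $\sigma>1$, then
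\begin{equation}\label{eq:tail}
r\Lip_B(Tv)\lesssim_\sigma\sum_{j\ge0}2^{-j}\fint_{2^jB}|v|\lesssim a_v(B).
\end{equation}
For $\phi\in C_c^\infty$ the commutator $[T,\phi]$ is compact on $L^2$. Indeed, the part of its kernel where $d(x,y)>\eps$ is square integrable, and the rest has norm $O(\eps)$.

Let $T$ have an $N\times N'$ symbol and let $A\in L^\infty(\RR^n;\CC^{N'\times N})$. We assume that
\begin{equation}\label{eq:L}
L=TA\quad\text{is invertible on }L^2(\RR^n;\CC^N).
\end{equation}
Since the matrices are rectangular, this includes sums $\sum T_jA_j$. With $\gamma=\|L\|^{-2}$ the operator $1-\gamma L^*L$ has norm less than one, and
\begin{equation}\label{eq:neumann}
L^{-1}=\gamma\sum_{j\ge0}(1-\gamma L^*L)^jL^*.
\end{equation}
By the Riesz--Thorin theorem the series also converges on $L^p$ for $p$ near $2$. We fix any $p\in(2,\infty)$ such that $L^{-1}$ is bounded for the $L^p$ norm, and any $q\in(2,p)$. By the \emph{data} we mean the $a_i$, $T$, $\alpha$, $\beta$, $p$, $q$, and upper bounds for $\|A\|_\infty$ and for the norms of $L^{-1}$ on $L^2$ and $L^p$. Implicit constants depend only on the data.

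\begin{theorem}\label{thm:schauder}
Assume \eqref{eq:L}. There are a weight $w$ with $w^{q/2}\in A_1$ and a measurable map $\cE:\RR^n\to\mathcal B(\ell^2,\CC^N)$ with $\|\cE\|^2\lesssim w$ that have the following property. If $B$ is a ball of radius $r$, $u\in L^2$, and $Lu$ is Lipschitz on $20B$, then there is $c:B\to\ell^2$, depending linearly on $u$, such that $u=\cE c$ almost everywhere on $B$ and
\[
\sup_B|c|+r^\alpha[c]_{\alpha,B}\lesssim\av w_B^{-1/2}\big(a_u(B)+r\Lip_{20B}(Lu)\big).
\]
\end{theorem}

Note that $w^{q/2}\in A_1$ implies $w\in A_1$ and $\av{w^{q/2}}_B^{2/q}\lesssim\av w_B$. Hence the theorem contains \eqref{intro1}, with exponent $q$, when $Lu=0$ on $20B$.

A \emph{Calder\'on--Zygmund operator} on $L^2(dw;\ell^2)$ is a bounded operator $S$ such that $Sf(x)=\int k(x,y)f(y)\,dw(y)$ for compactly supported $f$ and almost all $x$ outside its support. The kernel takes values in $\mathcal B(\ell^2)$ and, with $r=d(x,y)$ and $d(x,x')\le r/2$, it satisfies
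\begin{gather*}
\|k(x,y)\|\le\frac C{w(B(x,r))},\\
\|k(x,y)-k(x',y)\|+\|k(y,x)-k(y,x')\|\le\frac{C\,(d(x,x')/r)^\alpha}{w(B(x,r))}.
\end{gather*}
Let $\mathfrak A$ be the smallest algebra of operators on $L^2(\RR^n;\CC^N)$ that contains the singular integrals, the multiplications by bounded measurable matrices, and the inverse of each of its elements that is invertible on $L^2$.

\begin{theorem}\label{thm:main}
For every $R\in\mathfrak A$ there are a weight $w\in A_1$, a measurable field of isometries $J(x):\CC^N\to\ell^2$ and a Calder\'on--Zygmund operator $S$ on $L^2(dw;\ell^2)$ such that
\begin{equation}\label{eq:main}
Rf=w^{1/2}J^*S(Jw^{-1/2}f),\qquad f\in L^2(\RR^n;\CC^N).
\end{equation}
If the inverses taken in forming $R$ are bounded for the norms of $L^p$ and $L^{p'}$, and $2<q<p$, then one can arrange that $w^{q/2}\in A_1$.
\end{theorem}

\begin{remark}
The weight cannot be omitted, since $R$ need not be bounded on all $L^p$. The isometries cannot be omitted either, since the kernel of $A_1TA_2$ has no continuity. These objects depend on the coefficients and are not unique. We do not claim that $\ell^2$ can be replaced by a space of finite dimension.
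\end{remark}

\section{Correctors}\label{sec:corr}

\subsection{Carleson families}
A \emph{cube} of generation $k$ is a set $P=2^{-k}\circ(z+[0,1)^n)$ with $z\in\Z^n$. We write $P\in\cD_k$ and $\ell(P)=2^{-k}$. Up to a null set, $P$ is the ball with center $x_P$ and radius $\ell(P)$, which gives a meaning to $\sigma P$. We fix smooth functions $\Psi_P\ge0$ supported in $2P$, all translates and dilates of one function, with $\sum_{P\in\cD_k}\Psi_P=1$. The data are invariant under translations and dilations, so we can always normalize one cube to be $[0,1)^n$.

A family $\cC$ of cubes is \emph{Carleson} if $\sum_{P\in\cC,P\subset Q}|P|\lesssim|Q|$ for all cubes $Q$. By the Carleson embedding theorem this implies
\begin{equation}\label{eq:emb}
\sum_{P\in\cC}|P|\inf_P\Phi\lesssim\int\Phi\qquad(\Phi\ge0).
\end{equation}
Let $\mathcal O$ be the family of cubes whose parent has the origin in its closure. It is Carleson, because it has boundedly many cubes in each generation. Those members of $\mathcal O$ that do not themselves touch the origin are disjoint, and every cube outside $\mathcal O$ lies in one of them. All our stopping time constructions start from these cubes, and we add $\mathcal O$ to the resulting family. Every cube then has a smallest ancestor in the family, possibly itself.

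Let $\delta\in\{\frac12,\frac14,\dots\}$. We call $P$ \emph{$\delta$-interior} for $\cC$ if each $Q\in\cC$ that meets $\delta^{-1}P$ and has $\ell(Q)\ge\delta\ell(P)$ contains $\delta^{-1}P$. In that case, the cubes $P'$ that meet $\delta^{-1}P$ and have $\delta\ell(P)\le\ell(P')\le\ell(P)$ do not belong to $\cC$, and they have the same ancestors in $\cC$ as $P$.

\begin{lemma}\label{lem:interior}
If $\cC$ is Carleson, then so is the family of cubes that are not $\delta$-interior for $\cC$.
\end{lemma}

\begin{proof}
For any cube $Q$, the cubes $P$ with $\ell(P)\le\ell(Q)/\delta$ such that $\delta^{-1}P$ meets both $Q$ and $Q^c$ have total measure at most $C_\delta|Q|$. Indeed, those with $\ell(P)=2^{-j}\ell(Q)$ lie in a neighborhood of $\partial Q$ of measure $C_\delta2^{-j}|Q|$. If $P\subset P_1$ is not $\delta$-interior, then it is of this type either for $Q=P_1$ or for some $Q\in\cC$ with $Q\subset P_1$.
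\end{proof}

\subsection{Plane waves}
Fix $\xi_0\ne0$. For a large parameter $\lambda$ we put
\[
e_Q(x)=\one_Q(x)\exp\big(i(x-x_Q)\cdot((\lambda/\ell(Q))\circ\xi_0)\big).
\]
Then $\Lip_Qe_Q\lesssim\lambda/\ell(Q)$. For a singular integral $T$ with symbol $m$, Plancherel's theorem and dominated convergence give, uniformly in $Q$,
\begin{equation}\label{eq:wave}
|Q|^{-1/2}\|(T-m(\xi_0))e_Q\|_2\to0\qquad(\lambda\to\infty).
\end{equation}

Let $Q_0=[0,1)^n$. A \emph{chain} is a sequence $\cS_0=\{Q_0\},\cS_1,\cS_2,\dots$ of families of disjoint cubes such that each cube of $\cS_{j+1}$ is strictly contained in a cube of $\cS_j$. A \emph{block} is a set of consecutive indices. The next lemma says that, along any chain, an operator responds in the same way to the waves of many consecutive families.

\begin{lemma}\label{lem:stable}
Let $W$ be a finite sum of products of singular integrals and bounded multiplications. There is a constant $C_W$ with the following property. For every $\eps>0$, every sufficiently large $\lambda$ and every $h\ge1$, there is $h'$ such that, given a chain, a block of length $h'$ and a matrix function $f$ with $\|f\|_{L^4(Q_0)}\le1$, one can find $f'$ with $\|f'\|_{L^4(Q_0)}\le C_W$ and a sub-block of length $h$ on which
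\[
\sum_{Q\in\cS_j}\|W(e_Qf)-e_Qf'\|_{L^2(\RR^n)}^2\le\eps^2.
\]
The multiplications enter the constants only through their $L^\infty$ norms.
\end{lemma}

\begin{proof}
For multiplication by $A$ take $f'=Af$. The property passes to sums and products, by applying it twice on nested blocks. So let $W=T$ be a singular integral. It suffices to obtain the bound $C\eps^2$.

Let $\EE_jf$ equal $\av f_Q$ on each $Q\in\cS_j$ and $f$ elsewhere in $Q_0$. The $\EE_j$ are orthogonal projections with increasing ranges. Hence, given an integer $r$, every sufficiently long block contains indices $a$ and $b=a+h+r$ with $\|\EE_bf-\EE_af\|_2\le\eps$. We take the sub-block $a\le j<a+h$ and set
\[
g=f-\EE_bf=\sum_{P\in\cS_b}g_P,\qquad f'=m(\xi_0)\EE_af+Tg,
\]
where $g_P=(f-\av f_P)\one_P$. Then
\[
T(e_Qf)-e_Qf'=(T-m(\xi_0))(e_Q\EE_af)+T\big(e_Q(\EE_bf-\EE_af)\big)+[T,e_Q]g.
\]
As $\EE_af$ is constant on each $Q\in\cS_j$, the first term contributes at most $\eps^2$ for large $\lambda$, by \eqref{eq:wave}. The second contributes $C\eps^2$. For the third we average over signs. It is then enough to show that $\|[T,U]g\|_2\le C\eps$ for large $r$, uniformly over all finite sums $U=\sum\pm e_Q$ with $Q\in\cS_j$.

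Each $P\in\cS_b$ lies in some $Q\in\cS_j$, and $\ell(P)\le2^{-r}\ell(Q)$. Let $\sigma=\eps^4$ and $2^{-r}\le\sigma$. The cubes $P$ with $d(P,Q^c)<\sigma\ell(Q)$ have total measure $O(\sigma)$. By H\"older's inequality their part of $g$ has $L^2$ norm $O(\eps)$, so we may remove them from $g$. For the remaining cubes,
\[
|U(x)-U(x_P)|\le C_{\lambda,\sigma}\big(d(x,x_P)/\ell(Q)\big)^{1/2}\qquad(x\in\RR^n).
\]
Let $\widetilde U=U(x_P)$ on $P$. Then $\|T((U-\widetilde U)g)\|_2\le C_{\lambda,\sigma}2^{-r/2}$, and what is left of $[T,U]g$ is
\[
T(\widetilde Ug)-UTg=\sum_P(U(x_P)-U)\,Tg_P.
\]
The left-hand side is bounded in $L^4$. Using $L^2$ boundedness on $4P$ and $\int g_P=0$ outside $4P$, we have
\[
\int d(x,x_P)^{1/2}|Tg_P|\,dx\lesssim\ell(P)^{1/2}|P|^{1/2}\|g_P\|_2.
\]
So the right-hand side has $L^1$ norm at most $C_{\lambda,\sigma}2^{-r/2}$. By interpolation its $L^2$ norm is at most $\eps$ for large $r$.
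\end{proof}

\subsection{The corona decomposition}
The \emph{corrector} of a cube $Q$ is the $N\times N$ matrix function
\[
E_Q=L^{-1}(e_Q\,\mathrm{Id}).
\]
For every $\lambda$ we have $\|E_Q\|_p^p\lesssim|Q|$ and $\|E_Q\zeta\|_2\ge4\kappa|Q|^{1/2}|\zeta|$, where $\kappa>0$ depends only on the data. The point is that both bounds persist on most subcubes of $Q$.

\begin{proposition}\label{prop:corona}
There are $\lambda$, $K$ and a Carleson family $\cF\supset\mathcal O$ such that, if $P\notin\cF$ and $Q$ is its smallest ancestor in $\cF$, then
\begin{align}
\fint_{\sigma P}|E_Q|^p&\le K\qquad\quad\ (\sigma\ge1),\label{eq:upper}\\
\fint_P|E_Q\zeta|^2&\ge\kappa^2|\zeta|^2\qquad(\zeta\in\CC^N).\label{eq:lower}
\end{align}
All constants depend only on the data.
\end{proposition}

\begin{proof}
The stopping children of a cube $Q$ are the maximal cubes $P\subsetneq Q$ for which \eqref{eq:upper} or \eqref{eq:lower} fails. This defines $\cF$. Take any cube, normalize it to be $Q_0$, and let $(\cS_j)$ be the chain of its successive stopping descendants. It suffices to find an index $j$, bounded in terms of the data, such that $\cS_{j+1}$ covers at most half of $Q_0$.

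Let $\eps>0$, and let $W$ be a partial sum of \eqref{eq:neumann} with $\|W-L^{-1}\|\le\eps$. We apply Lemma \ref{lem:stable} to a multiple of $f=\mathrm{Id}$. This fixes $\lambda$. For any $h$ it gives $f'$ with $\|f'\|_4\lesssim C_W$ and a block of length $h$ inside $\{0,\dots,h'\}$ on which
\[
\sum_{Q\in\cS_j}\|E_Q-e_Qf'\|_2^2\le C\eps^2.
\]
The matrix $\Gamma=f'^*f'$ is bounded in $L^2(Q_0)$ independently of $h$. For $h$ large, the block therefore contains an index $j$ with $\|\EE_{j+1}\Gamma-\EE_j\Gamma\|_2\le\eps$. By Chebyshev's inequality, apart from cubes of total measure $C\eps^2$, every $P\in\cS_{j+1}$ and the cube $Q\in\cS_j$ containing it satisfy
\[
\|E_Q-e_Qf'\|_2^2\le\kappa^2|Q|,\quad\fint_P|E_Q-e_Qf'|^2\le\kappa^2,\quad|\av\Gamma_P-\av\Gamma_Q|\le\kappa^2.
\]
Let $|\zeta|=1$. The first inequality gives $\fint_Q|f'\zeta|^2\ge9\kappa^2$. The third then gives $\fint_P|f'\zeta|^2\ge8\kappa^2$, and the second gives \eqref{eq:lower}. So such a cube $P$ was selected because \eqref{eq:upper} fails. It therefore lies in $\{M(|E_Q|^p)>K\}$, a set of measure at most $C|Q|/K$.

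Altogether $\cS_{j+1}$ has measure at most $C\eps^2+C/K$, with $C$ independent of $\eps$, $\lambda$ and $K$. We choose $\eps$ and $K$ to make this at most $1/2$.
\end{proof}

We call the smallest ancestor of $P$ in $\cF$ its \emph{top}. A cube $P$ with top $Q$ is \emph{$\delta$-good} if it is $\delta$-interior for $\cF$ and
\begin{equation}\label{eq:good}
|\av{AE_Q}_{P'}-\av{AE_Q}_P|\le\delta\quad\text{for all cubes }P'\subset\delta^{-1}P,\ \ell(P')=\delta\ell(P).
\end{equation}
All other cubes, including those of $\cF$, are \emph{$\delta$-bad}.

\begin{lemma}\label{lem:bad}
The $\delta$-bad cubes form a Carleson family.
\end{lemma}

\begin{proof}
Fix a cube $P_1$. By Lemma \ref{lem:interior} and its proof, we need only count the $\delta$-interior cubes $P$ with $\delta^{-1}P\subset P_1$ that violate \eqref{eq:good}. The top $Q$ of such a cube either lies in $P_1$ or is the top of $P_1$, and $\delta^{-1}P\subset Q\cap P_1$.

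The functions $|P'|^{-1}\one_{P'}-|P|^{-1}\one_P$ are dyadic translates and dilates of finitely many step functions with mean zero. The usual almost orthogonality of such systems gives
\[
\sum_P|P|\max_{P'}|\av v_{P'}-\av v_P|^2\le C_\delta\|v\|_2^2.
\]
We take $v=\one_{Q\cap P_1}AE_Q$, for which $\|v\|_2^2\lesssim|Q\cap P_1|$. Thus the cubes in question with top $Q$ have total measure at most $C_\delta|Q\cap P_1|$. It remains to sum over $Q$.
\end{proof}

\section{The Schauder estimate}\label{sec:schauder}

In this section we prove Theorem \ref{thm:schauder}. For a cube $P$, let $\cH(P)$ be the space of all $u\in L^2$ such that $Lu$ is Lipschitz on $8P$, with the norm
\[
\|u\|_P=a_u(P)+\ell(P)\Lip_{8P}(Lu).
\]
In Steps 1--3 we normalize $P=[0,1)^n$, and $\eta$ is a smooth cut-off supported in $7P$ and equal to $1$ on $6P$.

\subsection*{Step 1. Localization}
Since $L(\eta u)=Lu-T((1-\eta)Au)$, the estimate \eqref{eq:tail} yields
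\begin{equation}\label{eq:loc}
\|L(\eta u)\|_2+\Lip_{5P}(L(\eta u))\lesssim\|u\|_P.
\end{equation}
We also have the following compactness property. \emph{Let $\phi\in C_c^\infty$ be supported in a ball $B$. The functions $L(\phi u)$ with $a_u(P)+\Lip_B(Lu)\le1$ lie in a compact subset of $L^2$ that depends only on $\phi$, $B$ and the data.}

To see this, put $v=\one_{2B}Au$, which is bounded in $L^2$, and write $L(\phi u)=\phi Tv+[T,\phi]v$. The commutator is compact. The functions $Tv=Lu-T(\one_{(2B)^c}Au)$ are bounded in $L^2$ and uniformly Lipschitz on $B$, so the Arzel\`a--Ascoli theorem applies to them.

\subsection*{Step 2. Limits of good cubes}
Consider operators $L_i=TA_i$ with the same data, each with a $\delta_i$-good cube normalized to be $P$, where $\delta_i\to0$. Let $E_i$ be the corrector of its top. Then $L_iE_i$ has Lipschitz constant $O(\delta_i)$ on $\delta_i^{-1}P$. By \eqref{eq:upper} and \eqref{eq:good}, a subsequence of $A_iE_i$ converges weakly in $L^2_{loc}$ to a constant matrix $\bar A$. Put $\bar L=T\bar A$. For $c\in C_c^\infty(\RR^n;\CC^N)$ we claim that
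\begin{equation}\label{eq:strong}
L_i(E_ic)=T(A_iE_ic)\to\bar Lc\qquad\text{strongly in }L^2.
\end{equation}
Weak convergence is clear. Step 1, applied to the columns of $E_i$, makes it strong.

Take $c=e^{ix\cdot(t\circ\xi)}\eta\,\zeta$ with $\xi\ne0$. By \eqref{eq:lower},
\[
\kappa|\zeta|\le\|E_ic\|_2\lesssim\|L_i(E_ic)\|_2.
\]
Letting first $i\to\infty$ and then $t\to\infty$, we obtain $|\zeta|\lesssim|m(\xi)\bar A\zeta|$. The matrix $m(\xi)\bar A$ is square. Hence $\bar L^{-1}$ is a singular integral, with bounds that depend only on the data.

\subsection*{Step 3. Decay of the excess}
Let $\theta\le1/16$ be a power of two. A \emph{successor} of $P$ is a cube $P'$ with $\ell(P')=\theta\ell(P)$ and $2P'\cap2P\ne\emptyset$.

We attach to each cube $P$ a matrix function $G_P$. If $P$ is $\delta$-good, then $G_P$ is the corrector of its top. If $P$ is $\delta$-bad, then $G_P$ is the row of the blocks $L^{-1}(\Psi_I\,\mathrm{Id})$, where $I$ runs through the cubes $I\subset\delta^{-1}P$ with $\ell(I)=\delta\ell(P)$. In both cases
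\begin{equation}\label{eq:G}
\fint_{3P}|G_P|^p\le C_\delta.
\end{equation}
We claim that $\theta$ and $\delta$ can be chosen, in terms of the data, so that for every cube $P$ and every successor $P'$ there is a linear map $u\mapsto\zeta$ on $\cH(P)$ with
\begin{equation}\label{eq:decay}
|\zeta|\lesssim\|u\|_P,\qquad\|u-G_P\zeta\|_{P'}\le\theta^\alpha\|u\|_P.
\end{equation}
Let $\|u\|_P\le1$. In this step $C$ is independent of $\theta$ and $\delta$. We have $2^jP'\subset4P$ when $2^j\theta\le1$, and for any $v$,
\begin{equation}\label{eq:split}
a_v(P')^2\le\sum_{2^j\theta\le1}4^{-\beta j}\fint_{2^jP'}|v|^2+C\theta^{2\beta}a_v(P)^2.
\end{equation}

Suppose first that $P$ is bad. Let $g=L(\eta u)$ and $\zeta=(\av g_I)_I$. Then $G_P\zeta=L^{-1}g_\delta$ with $g_\delta=\sum_I\av g_I\Psi_I$. By \eqref{eq:loc}, $\|g_\delta\|_2+\Lip_{4P}g_\delta\le C$ for small $\delta$. The maps $g\mapsto g_\delta$ converge strongly to the identity as $\delta\to0$, hence uniformly on the compact set of Step 1. On $4P$ we have $u-G_P\zeta=L^{-1}(g-g_\delta)$. So \eqref{eq:split} gives
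\[
\|u-G_P\zeta\|_{P'}\le C\theta^\beta+C_\theta\|g-g_\delta\|_2\le2C\theta^\beta
\]
when $\delta$ is small in terms of $\theta$.

Now let $P$ be good, and fix $\alpha'\in(\alpha,\beta)$. We first show that
\begin{equation}\label{eq:min}
\min_\zeta a_{u-G_P\zeta}(P')\le C_1\theta^{\alpha'}
\end{equation}
when $\delta$ is small in terms of $\theta$, with $C_1$ depending only on the data. If this fails, there are a sequence as in Step 2, a fixed $P'$, and functions $u_i$ with $\|u_i\|_P\le1$ that violate \eqref{eq:min}. By Step 1 we may assume that $L_i(\eta u_i)\to g$ in $L^2$, where $\|g\|_2+\Lip_{5P}g\le C$.

The function $\bar u=\bar L^{-1}g$ has norm at most $C$ in $L^2$ and in $C^{\alpha'}(\frac92P)$. Given $\eps>0$, choose $c\in C_c^\infty$ with $\|c-\bar u\|_2\le\eps$ and $\|c\|_{C^{\alpha'}(4P)}\le C$. By \eqref{eq:strong},
\[
\limsup_i\|\eta u_i-E_ic\|_2\le C\|g-\bar Lc\|_2\le C\eps.
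\]
Put $\zeta=c(x_{P'})$. On $4P$ we have $u_i-E_i\zeta=(\eta u_i-E_ic)+E_i(c-\zeta)$. When $\delta_i\le\theta$, the cube $P'$ has the same top as $P$, so \eqref{eq:upper} holds for $E_i$ on $P'$. Hence, for $2^j\theta\le1$,
\[
\limsup_i\Big(\fint_{2^jP'}|u_i-E_i\zeta|^2\Big)^{1/2}\le C_\theta\eps+C(2^j\theta)^{\alpha'}.
\]
Since $\alpha'<\beta$, the inequality \eqref{eq:split} gives $\limsup_ia_{u_i-E_i\zeta}(P')\le C_\theta\eps+C\theta^{\alpha'}$. This is a contradiction if $C_1=2C$ and $\eps$ is small.

The norm $v\mapsto a_v(P')$ is Hilbertian, so the minimizer $\zeta$ in \eqref{eq:min} is linear in $u$. By \eqref{eq:lower} it satisfies $\kappa|\zeta|\le a_u(P')\le C_\theta$. Consequently
\[
\theta\Lip_{8P'}\big(L(u-G_P\zeta)\big)\le\theta+C_\theta\delta.
\]
In both cases \eqref{eq:decay} follows by choosing first $\theta$ and then $\delta$. These parameters are now fixed, and we speak simply of good and bad cubes.

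\subsection*{Step 4. Iteration}
Let $u\in\cH(P_0)$ with $\|u\|_{P_0}\le1$. A \emph{path} of length $k$ is a sequence $\gamma=(P_0,\dots,P_k)$ in which each cube is a successor of the previous one. Applying \eqref{eq:decay} along paths, we define $u_{(P_0)}=u$ and
\[
u_\gamma=u_{(P_0,\dots,P_{k-1})}-G_{P_{k-1}}\zeta_\gamma,\qquad\|u_\gamma\|_{P_k}\le\theta^{k\alpha},\quad|\zeta_\gamma|\lesssim\theta^{k\alpha}.
\]
The functions $\Psi_\gamma=\Psi_{P_1}\cdots\Psi_{P_k}$, for the paths of length $k$, form a partition of unity on $2P_0$. By induction on $k$ we have there
\begin{equation}\label{eq:paths}
u=\sum_{j=1}^k\sum_{|\gamma|=j}\Psi_\gamma G_{P_{j-1}}\zeta_\gamma+\sum_{|\gamma|=k}\Psi_\gamma u_\gamma.
\end{equation}
For a fixed last cube $P_k=P$,
\[
\sum_\gamma\sup_{2P}\Psi_\gamma\le\prod_{j=1}^{k-1}\sum_{P_j}\sup_{2P}\Psi_{P_j}\le\prod_{j=1}^{k-1}(1+C\theta^{k-j})\lesssim1.
\]
So the last sum in \eqref{eq:paths} is $O(\theta^{k\alpha}|P_0|)$ in $L^1(2P_0)$. Changing one factor at a time, we also find for $x,y\in2P_0$ that
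\[
\sum_{|\gamma|=k}|\Psi_\gamma(x)-\Psi_\gamma(y)|\lesssim\sum_{j=1}^k\frac{d(x,y)}{\theta^j\ell(P_0)}\lesssim\frac{d(x,y)}{\theta^k\ell(P_0)}.
\]
We collect the terms of \eqref{eq:paths} according to $P=P_{j-1}$. This gives $u=\sum_PG_Pb_P$ in $L^1(2P_0)$, summed by generations over the cubes with $\ell(P)\le\ell(P_0)$. Each $b_P$ is linear in $u$, vanishes outside $2P$, and satisfies
\begin{equation}\label{eq:bP}
\sup_{2P_0}|b_P|+\ell(P)\Lip_{2P_0}b_P\lesssim(\ell(P)/\ell(P_0))^\alpha.
\end{equation}

\subsection*{Step 5. The weight}
We divide the cubes into \emph{classes}. The good cubes with a given top form one class, and each bad cube forms a class by itself. On a class $\mathcal G$ the function $G_P=G_{\mathcal G}$ does not depend on $P$. Define the sublinear operator
\[
\mathcal Nf=\sum_{\mathcal G}|G_{\mathcal G}|^2\sup_{P\in\mathcal G}\av{|f|}_P\one_{2P}.
\]
We claim that $\mathcal N$ is bounded on $L^r$ for $1<r<p/2$.

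Let $f,h\ge0$, $s=(p/2)'$ and $\Phi=Mf\cdot M_sh$. Given a class $\mathcal G$ and $t>0$, let $P_j$ be the maximal cubes of $\mathcal G$ with $\av f_{P_j}>t$. The supremum in the definition of $\mathcal N$ exceeds $t$ only on $\bigcup3P_j$. By \eqref{eq:G} and H\"older's inequality,
\[
\int_{3P_j}|G_{\mathcal G}|^2h\lesssim|P_j|\inf_{P_j}M_sh.
\]
We sum in $j$ and integrate in $t$. Since the cubes containing a given point are nested, the contribution of $\mathcal G$ to $\int h\,\mathcal Nf$ is at most a constant times
\[
\int\Big(\sup_{x\in P\in\mathcal G}\av f_P\Big)\Big(\sup_{x\in P\in\mathcal G}\inf_PM_sh\Big)\,dx\le\int\sup_{x\in P\in\mathcal G}\inf_P\Phi\,dx.
\]
For a bad cube $P$ the right-hand side is $|P|\inf_P\Phi$. For the good class with top $Q$, let $Q'$ run through the maximal cubes of $\cF$ strictly inside $Q$. Then the right-hand side is at most
\[
\sum_{Q'}|Q'|\inf_{Q'}\Phi+\int_{Q\setminus\bigcup Q'}\Phi.
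\]
We sum over all classes using \eqref{eq:emb}, Proposition \ref{prop:corona} and Lemma \ref{lem:bad}. Since $r'>s$, this gives $\int h\,\mathcal Nf\lesssim\int\Phi\lesssim\|f\|_r\|h\|_{r'}$, as claimed.

Now fix $r\in(q/2,p/2)$. Let $C_0$ be a bound for $\mathcal R=M_{q/2}+\mathcal N$ on $L^r$, and set
\[
w=\sum_{k\ge0}(2C_0)^{-k}\mathcal R^k\one_{[0,1)^n}.
\]
Then $w\in L^r$ and $M_{q/2}w+\mathcal Nw\le2C_0w$. In particular $w^{q/2}\in A_1$.

\subsection*{Step 6. The frame}
Let $\mathcal W\supset\mathcal O$ be the stopping family in which the children of $Q$ are the maximal subcubes $P$ with $\av w_P>2\av w_Q$. It is Carleson. For a cube $P$ with smallest ancestor $Q$ in $\mathcal W$, let $\omega_P$ be the power of two with $\omega_P\le\av w_Q<2\omega_P$. By \eqref{eq:A1}, $\omega_P\approx\av w_P$.

The \emph{label} of $P$ is the pair $s(P)=(\mathcal G,\omega_P)$, where $\mathcal G$ is its class. For a label $s=(\mathcal G,\omega)$, let $\ell^2_s$ be the finite dimensional space on which $G_{\mathcal G}(x)$ acts, and let $\Omega_s=\bigcup_{s(P)=s}2P$. We take $\ell^2=\bigoplus_s\ell^2_s$, with coordinate projections $\pi_s$, and define
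\[
\cE(x)\zeta=\omega^{1/2}\one_{\Omega_s}(x)\,G_{\mathcal G}(x)\zeta\qquad(\zeta\in\ell_s^2).
\]
Summing a geometric series in $\omega$ for each class, we get $\|\cE\|^2\lesssim\mathcal Nw\lesssim w$. By \eqref{eq:lower},
\begin{equation}\label{eq:framelower}
\int_P|\cE\zeta|^2\gtrsim w(P)|\zeta|^2\qquad\text{if $P$ is good and }\zeta\in\ell^2_{s(P)}.
\end{equation}

Let $\cX(P_0)$ be the space of families $(c_P)_{\ell(P)\le\ell(P_0)}$ of maps $c_P:2P_0\to\ell^2_{s(P)}$, with $c_P=0$ outside $2P$, for which
\[
\|c\|_{\cX(P_0)}=\sup_P\Big(\frac{\ell(P_0)}{\ell(P)}\Big)^\alpha\big(\sup|c_P|+\ell(P)\Lip c_P\big)<\infty.
\]
We write $c(x)=\sum_Pc_P(x)$. The balls $2P$ of one generation have bounded overlap. Summing over generations, we obtain
\begin{equation}\label{eq:holder}
\sup_{2P_0}|c|+\ell(P_0)^\alpha[c]_{\alpha,2P_0}\lesssim\|c\|_{\cX(P_0)}.
\end{equation}
Moreover, if all cubes $P$ with $x\in2P$ and $t<\ell(P)\le\ell(P_0)$ have label $s$, then
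\begin{equation}\label{eq:offlabel}
|c(x)-\pi_sc(x)|\lesssim(t/\ell(P_0))^\alpha\|c\|_{\cX(P_0)}.
\end{equation}

With $b_P$ from Step 4, put $c_P=\omega_P^{-1/2}b_P\in\ell^2_{s(P)}$. Only cubes $P\subset5P_0$ contribute, and for these \eqref{eq:A1} gives $\omega_P\gtrsim\av w_{P_0}$. By \eqref{eq:bP} we have constructed a linear map $u\mapsto c$ from $\cH(P_0)$ to $\cX(P_0)$ with
\begin{equation}\label{eq:coord}
u=\cE c\ \text{ on }2P_0,\qquad\|c\|_{\cX(P_0)}\lesssim\av w_{P_0}^{-1/2}\|u\|_{P_0}.
\end{equation}
Given a ball $B$ of radius $r$, take the cube $P_0$ with $r\le\ell(P_0)<2r$ that contains its center. Then $B\subset2P_0$ and $8P_0\subset20B$. Theorem \ref{thm:schauder} follows from \eqref{eq:coord} and \eqref{eq:holder}. \qed

\section{Calder\'on--Zygmund dilations}\label{sec:dil}

We keep $w$ and $\cE$ from the previous section. A linear map $U$ from a Hilbert space to $L^2(2P;\CC^N)$ is \emph{regular} if $Uv=\cE c$, where $c\in\cX(P)$ is linear in $v$ and
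\[
\|c\|_{\cX(P)}\lesssim w(P)^{-1/2}\|v\|.
\]
By \eqref{eq:coord}, every map into $\cH(P)$ of norm $O(|P|^{-1/2})$ is regular. Two cubes $P,P'\in\cD_j$ are \emph{separated} if $28\le2^jd(x_P,x_{P'})\le132$.

\begin{proposition}\label{prop:criterion}
Let $R$ be bounded on $L^2(\RR^n;\CC^N)$. Suppose that $\one_{2P}R\one_{2P'}=UV^*$ for all separated $P,P'$, where $U$ and $V$ are regular with uniform constants. Then there are a Calder\'on--Zygmund operator $S$ on $L^2(dw;\ell^2)$ and a bounded matrix function $b$ such that
\[
Rf=\cE S(w^{-1}\cE^*f)+bf.
\]
\end{proposition}

\begin{proof}
The kernel of $S$ is given by the hypothesis. The work lies in proving that $S$ is bounded on all of $L^2(dw;\ell^2)$, whereas only its compression by $\cE$ is known to be bounded.

\subsection*{Step 1. The kernel}
For separated $P,P'$ write $Uv(x)=\cE(x)C(x)v$ and $Vv(y)=\cE(y)C'(y)v$. Put $k_{P,P'}(x,y)=C(x)C'(y)^*$. Then $R$ has a kernel $\mathcal K$ off the diagonal, which equals $\cE(x)k_{P,P'}(x,y)\cE(y)^*$ on $2P\times2P'$.

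Choose a Lipschitz function $\chi\ge0$ supported in $[32,128]$ with $\sum_j\chi(2^jt)=1$ for $t>0$. Let $\chi_j(x,y)=\chi(2^jd(x,y))$ and
\[
k_j(x,y)=\chi_j(x,y)\sum_{P,P'\in\cD_j}\Psi_P(x)\Psi_{P'}(y)k_{P,P'}(x,y).
\]
Only separated pairs occur, and $\cE(x)k_j(x,y)\cE(y)^*=\chi_j\mathcal K$. By \eqref{eq:holder}, $k_j$ is bounded by $C/w(B(x,2^{-j}))$ and satisfies the corresponding H\"older estimate at scale $2^{-j}$ in both variables. So $k=\sum k_j$ satisfies the required kernel estimates, and
\begin{equation}\label{eq:size}
|\mathcal K(x,y)|\lesssim\frac{w(x)^{1/2}w(y)^{1/2}}{w(B(x,d(x,y)))}.
\end{equation}

For $P\in\cD_j$ and functions $f,g:\RR^n\to\ell^2$ bounded by $1$, let
\[
\Lambda_P(f,g)=\int_P\int_{129P}\langle k_j(x,y)f(y),g(x)\rangle\,dw(y)\,dw(x).
\]
Then $|\Lambda_P(f,g)|\lesssim w(P)$. In Steps 2--4 we prove, for every cube $P_0$ and every integer $\nu$, that
\begin{equation}\label{eq:testing}
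\Big|\sum_{P\subset P_0,\ \ell(P)\ge2^{-\nu}}\Lambda_P(f,g)\Big|\lesssim w(P_0).
\end{equation}

\subsection*{Step 2. Reduction to one label}
Let $\cC$ consist of $\mathcal W$, the bad cubes and their dyadic children. This family is Carleson. A cube outside $\cC$ is good and has the same label as its parent. Call $P$ \emph{exceptional} if it is not $2^{-8}$-interior for $\cC$. If $P$ is not exceptional, then all cubes of size $\ell(P)$ or $\ell(P)/2$ that meet $256P$ are good and have the label of $P$.

By Lemma \ref{lem:interior}, \eqref{eq:emb} and \eqref{eq:A1}, the sum of $w(P)$ over the exceptional cubes in $P_0$ is $O(w(P_0))$. The other cubes in \eqref{eq:testing} split into connected components under the parent relation. Each component is a finite tree, whose root is $P_0$ or a child of an exceptional cube in $P_0$. It therefore suffices to show, for one such tree $\cT$ with root $Q$, that
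\begin{equation}\label{eq:tree}
\Big|\sum_{P\in\cT}\Lambda_P(f,g)\Big|\lesssim w(Q).
\end{equation}
All cubes of $\cT$ have the same label $s$.

Let $\cT^+$ consist of the cubes that meet $140P$ for some $P\in\cT$ of the same size. Let $\Omega\subset142Q$ be the union of those of size $\ell(Q)$. Every smaller cube of $\cT^+$ has its parent in $\cT^+$. Hence the cubes outside $\cT^+$ whose parent is in $\cT^+$ form a finite partition $\mathcal I$ of $\Omega$. It has the following properties.
\begin{enumerate}
\item[(i)] Each $I\in\mathcal I$ is good and has label $s$.
\item[(ii)] If $I$ meets $140P$ with $P\in\cT$, then $\ell(I)<\ell(P)$.
\item[(iii)] If $x\in I$, then all cubes $P'$ with $x\in2P'$ and $\ell(I)<\ell(P')\le\ell(Q)$ have label $s$.
\end{enumerate}
For (iii), note that the ancestor of $I$ of size $\ell(P')$ belongs to $\cT^+$. So $P'$ meets $256P$ for some $P\in\cT$ of that size.

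\subsection*{Step 3. Change of test functions}
Let $P\in\cT\cap\cD_j$ and $x\in P$. Let $y\in I$, where $I\in\mathcal I$ meets $129P$. By (iii), \eqref{eq:offlabel} and \eqref{eq:holder},
\[
\|k_j(x,y)-k_j(x,x_I)\pi_s\|\lesssim\frac{(\ell(I)/\ell(P))^\alpha}{w(P)}.
\]
Suppose that $f_0$ is bounded and $\int_I\pi_sf_0\,dw=0$ for all $I\in\mathcal I$. Then, by (ii),
\[
\sum_{P\in\cT}|\Lambda_P(f_0,g)|\lesssim\sum_{I\in\mathcal I}w(I)\sum_{P\in\cT:\,129P\cap I\ne\emptyset}\Big(\frac{\ell(I)}{\ell(P)}\Big)^\alpha\lesssim w(\Omega)\lesssim w(Q).
\]
The same argument applies to the second function, because each $P\in\cT$ is a union of cubes of $\mathcal I$.

By (i) and \eqref{eq:framelower} there are $\zeta_I\in\ell_s^2$ with $|\zeta_I|\lesssim1$ and
\[
\pi_s\int_I\cE^*\cE\zeta_I\,dx=\int_I\pi_sf\,dw.
\]
Put $\tilde f=\sum_I\one_I\cE\zeta_I$. Then $|\tilde f|\lesssim w^{1/2}\one_\Omega$, and $f_0=f-w^{-1}\cE^*\tilde f$ is as above. Define $\tilde g$ from $g$ in the same way. Up to an error $O(w(Q))$, the sum in \eqref{eq:tree} equals
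\begin{equation}\label{eq:compressed}
\int_Q\int_\Omega\Big(\sum_j\sum_{P\in\cT\cap\cD_j}\one_P(x)\chi_j(x,y)\Big)\langle\mathcal K(x,y)\tilde f(y),\tilde g(x)\rangle\,dy\,dx.
\end{equation}

\subsection*{Step 4. Use of the boundedness of $R$}
The maximal subcubes $Q'$ of $Q$ that are not in $\cT$ partition $Q$. Let $x\in Q'$ and $y\in\Omega$. The bracket in \eqref{eq:compressed} is then the sum of $\chi_j(x,y)$ over $\ell(Q')<2^{-j}\le\ell(Q)$. It agrees with $\one_{(3Q')^c}(y)$ unless $d(x,y)\approx\ell(Q')$ or $d(x,y)\approx\ell(Q)$. By \eqref{eq:size}, the integral of $|\mathcal K(x,y)||\tilde f(y)|$ over these two annuli is $O(w(x)^{1/2})$. Thus \eqref{eq:compressed} equals
\[
\int_Q\langle R\tilde f,\tilde g\rangle-\sum_{Q'}\int_{Q'}\langle R(\one_{3Q'}\tilde f),\tilde g\rangle+O(w(Q)).
\]
Since $R$ is bounded on $L^2$, this is at most a constant times $w(\Omega)+\sum w(3Q')\lesssim w(Q)$. This proves \eqref{eq:tree}, and with it \eqref{eq:testing}.

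\subsection*{Step 5. Conclusion}
Let $S_\nu$ have kernel $\sum_{|j|\le\nu}k_j$. Its norm $N_\nu$ on $L^2(dw;\ell^2)$ is finite by Schur's test. Let $|f|\le1$ and let $P_0$ be a cube. By \eqref{eq:testing}, applied to $P_0$ or to its subcubes of generation $-\nu$, the terms of $S_\nu f$ with $2^{-j}\le\ell(P_0)$ add up to a function of norm $O(w(P_0))$ in $L^1(P_0,dw)$. The sum of the other terms has oscillation $O(1)$ on $P_0$.

Hence the dyadic sharp function of $S_\nu f$ with respect to $dw$ is bounded by $C\|f\|_\infty$. Its norm in $L^2(dw)$ is at most $CN_\nu\|f\|_{L^2(dw)}$. By the theorems of Marcinkiewicz and Fefferman--Stein, $S_\nu$ has norm at most $CN_\nu^{1/2}$ on $L^4(dw;\ell^2)$. The same holds for $S_\nu^*$, because $k_j(y,x)^*$ has the same properties with respect to $R^*$. Interpolation between $L^4$ and $L^{4/3}$ gives $N_\nu\lesssim N_\nu^{1/2}$, so $N_\nu\lesssim1$.

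Let $S$ be a weak limit point of $(S_\nu)$. It is a Calder\'on--Zygmund operator with kernel $k$. The operator $R-\cE Sw^{-1}\cE^*$ is bounded on $L^2$, and its sesquilinear form vanishes on pairs of functions with disjoint compact supports. By approximation it commutes with all indicator functions. It is therefore multiplication by a bounded matrix.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with a standard linearization from ring theory \cite{Co}. We claim that every $R\in\mathfrak A$ can be written as $Z_1L^{-1}Z_2$, where $Z_1,Z_2$ are constant matrices and $L=T+A$ is an invertible sum of a singular integral and a bounded multiplication, acting on a larger number of components.

Suppose that $X$ is a generator, $R=Z_1L^{-1}Z_2$ and $R'=Z_1'L'^{-1}Z_2'$. The operators $X$, $RR'$ and, when it exists, $R^{-1}$ are obtained from corners of the inverses of
\[
\begin{pmatrix}1&-X\\0&1\end{pmatrix},\qquad\begin{pmatrix}L&-Z_2Z_1'\\0&L'\end{pmatrix},\qquad\begin{pmatrix}L&Z_2\\Z_1&0\end{pmatrix}.
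\]
For $R+R'$ we use $L\oplus L'$. This proves the claim. Passing to $\big(\begin{smallmatrix}0&L\\L^*&0\end{smallmatrix}\big)$, we may assume that $T$ and $A$ are self-adjoint. Under the additional assumption of the theorem, the block inversion formulas show that $L^{-1}$ is bounded on $L^p$. Since $L=(T,1)\binom1A$ is of the form \eqref{eq:L}, Section \ref{sec:schauder} provides $w$ and $\cE$.

Next we verify the hypothesis of Proposition \ref{prop:criterion} for $L^{-1}$. Let $P,P'$ be separated, and by scaling let $\ell(P)=1$. Take real smooth cut-offs $\eta,\eta'$ equal to $1$ on $9P,9P'$ and supported in $10P,10P'$. As $\eta\eta'=0$ and $A$ commutes with the cut-offs,
\[
L\,\eta L^{-1}\eta'\,L=[T,\eta]L^{-1}\big(L\eta'-[T,\eta']\big)=-\eta T\eta'-[T,\eta]L^{-1}[T,\eta'].
\]
The right-hand side equals $X_1Y_1^*+X_2Y_2^*$, where
\[
X_1=-(1-\Delta)^{-n},\quad Y_1=\eta'T\eta(1-\Delta)^n,\quad X_2=[T,\eta]L^{-1},\quad Y_2=[T,\eta'].
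\]
These four operators are bounded on $L^2$. The $X_i$ map $L^2$ boundedly to functions that are Lipschitz on $8P$, and the $Y_i$ do the same on $8P'$. For $X_1$ this is the Sobolev embedding. The kernel of $Y_1$ is smooth and compactly supported. For the commutators we use \eqref{eq:tail}, since $[T,\eta]v=-T((1-\eta)v)$ on $9P$. Thus $L^{-1}X_i$ and $L^{-1}Y_i$ map $L^2$ boundedly into $\cH(P)$ and $\cH(P')$, and
\[
\eta L^{-1}\eta'=\sum_{i=1}^2(L^{-1}X_i)(L^{-1}Y_i)^*.
\]
This is the required factorization, through $L^2\oplus L^2$.

We obtain $L^{-1}=\cE S_1w^{-1}\cE^*+b$. The fields $X=w^{-1/2}\cE^*Z_1^*$ and $Y=w^{-1/2}\cE^*Z_2$ are bounded, and
\[
R=w^{1/2}(X^*S_1Y+Z_1bZ_2)\,w^{-1/2}.
\]
For a small constant $\eps>0$, the column
\[
J=\eps\big(X,\ Y,\ 1,\ (\eps^{-2}-1-X^*X-Y^*Y)^{1/2}\big)^{\top}
\]
is a field of isometries from $\CC^N$ into $\ell^2\oplus\ell^2\oplus\CC^N\oplus\CC^N\cong\ell^2$. Let $S$ be the block operator with $\eps^{-2}S_1$ in position $(1,2)$, with $\eps^{-2}Z_1bZ_2$ in position $(3,3)$, and with zeros elsewhere. Then \eqref{eq:main} holds.
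\end{proof}

\section{Consequences}\label{sec:cons}

\subsection{Norm inequalities}
The space $(\RR^n,d,dw)$ is of homogeneous type. On such a space, Hilbert space valued Calder\'on--Zygmund operators are of weak type $(1,1)$ and bounded on $L^r(v\,dw)$ for $1<r<\infty$ and all Muckenhoupt weights $v\in A_r(dw)$, see \cite{CW,Lo}. These bounds pass to $J^*SJ$.

\begin{corollary}\label{cor:norms}
If \eqref{eq:main} holds, then $w^{-1/2}Rw^{1/2}$ is of weak type $(1,1)$ for $dw$ and bounded on $L^r(v\,dw)$ for all $1<r<\infty$ and $v\in A_r(dw)$. In particular, $R$ is bounded on $L^r(w^{1-r/2}dx)$.
\end{corollary}

\begin{remark}
If $w^{q/2}\in A_1$, then $v=w^{q/2-1}\in A_1(dw)$. The corollary, applied to $R$ and $R^*$, then shows that $R$ is bounded on the unweighted spaces $L^q$ and $L^{q'}$. So the range $q<p$ in Theorem \ref{thm:main} is optimal up to the endpoint, and the whole Meyers range can be read off from the weights.
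\end{remark}

\subsection{Classical kernels}
Locally the weight can be moved into the outer factors.

\begin{corollary}
Let $R\in\mathfrak A$ and let $B$ be a ball. There are $q>2$, a function $F\in L^q(B;\mathcal B(\ell^2,\CC^N))$ and a Calder\'on--Zygmund operator $S_0$ on the unweighted space $L^2(\RR^n;\ell^2)$ such that $\one_BR\one_B=FS_0F^*$.
\end{corollary}

\begin{proof}
Choose $w$ with $w^{q/2}\in A_1$, which is possible for some $q>2$ by \eqref{eq:neumann}. Take $F=\one_Bw^{1/2}J^*$ and $S_0f=\phi S(w^{-1}\phi f)$, where $\phi\in C_c^\infty$ equals $1$ on $B$. By \eqref{eq:A1}, $w$ is bounded from below on bounded sets. This gives both the $L^2(dx)$ bound for $S_0$ and the unweighted estimates for its kernel $\phi(x)k(x,y)\phi(y)$.
\end{proof}

\subsection{General Calder\'on--Zygmund operators}
Theorem \ref{thm:main} is not a formal consequence of $L^p$ bounds and decay. It fails if general Calder\'on--Zygmund operators are admitted as generators. We show this with the operator behind Tchamitchian's example \cite{Tc}.

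Let $(\psi_I)$ be an orthonormal basis of compactly supported $C^2$ wavelets on $\RR$. Let $V\psi_I=\psi_{I_1}$, where $I_k$ is the leftmost subinterval of $I$ of length $2^{-k}|I|$. Then $V$ is an isometry and a Calder\'on--Zygmund operator. Fix $2^{-1/2}<a<1$ and suppose that $R=(1-aV)^{-1}$ satisfies \eqref{eq:main}. Corollary \ref{cor:norms} gives
\[
a^k=\langle R\psi_I,\psi_{I_k}\rangle\le C_r\|\psi_I\|_{L^r(w^{1-r/2})}\|\psi_{I_k}\|_{L^{r'}(w^{1-r'/2})}.
\]
Let $r>2$, and let $I$ shrink to a common Lebesgue point of the two weights. The powers of $w$ cancel in the limit, and $a^k\le C_r2^{-k(1/2-1/r)}$ for all $k$. This is false for large $r$.

\section{Riesz transforms and functional calculus}\label{sec:riesz}

In this section all $a_i=1$. Let $A\in L^\infty(\RR^n;\CC^{n\times n})$ satisfy
\begin{equation}\label{eq:ell}
\operatorname{Re}\langle A\zeta,\zeta\rangle\ge\lambda_0|\zeta|^2
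\end{equation}
with $\lambda_0>0$, and let $H=-\dv A\nabla$. We use three standard facts, for which see \cite{Au}. First, $\varphi(H)$ is bounded on $L^2$ if $\varphi$ is bounded and holomorphic on an open sector wider than the numerical range of $H$. Second, $\nabla H^{-1/2}$ is bounded on $L^2$ \cite{AHLMT}. Third, for $z$ outside such a sector,
\begin{equation}\label{eq:gaffney}
\|\one_E(z-H)^{-1}\one_F\|\lesssim|z|^{-1}e^{-c|z|^{1/2}d(E,F)}.
\end{equation}
We regard $\varphi(H)$ and $\nabla H^{-1/2}$ as operators on $L^2(\RR^n;\CC^{1+n})$ by adding zero entries.

\begin{theorem}\label{thm:riesz}
There are $w\in A_1$ and a field of isometries $J$, depending only on $A$ and $\alpha$, such that the Riesz transform $\nabla H^{-1/2}$ and each operator $\varphi(H)$ as above has the form \eqref{eq:main} with a Calder\'on--Zygmund operator $S$.
\end{theorem}

\begin{proof}
Let $\Pi=-\nabla(-\Delta)^{-1}\dv$ be the orthogonal projection onto gradients. The operator
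\begin{equation}\label{eq:LA}
L_A=1-\Pi+\Pi A
\end{equation}
is block triangular with respect to $\Pi$, and it is invertible by the Lax--Milgram lemma. We apply Section \ref{sec:schauder} to the direct sum of the scalar identity, $L_A$, $L_{A^*}$, and the self-adjoint linearizations of $L_A^{-1}$ and $L_{A^*}^{-1}$. This gives one weight and one frame for which \eqref{eq:coord} holds for each summand. By the proof of Theorem \ref{thm:main} and Corollary \ref{cor:norms}, $L_A^{-1}$ and $L_{A^*}^{-1}$ are bounded for the norms
\[
\|f\|_{(r)}=\|w^{-1/2}f\|_{L^r(dw)},\qquad1<r<\infty.
\]
It remains to check the hypothesis of Proposition \ref{prop:criterion}. The isometries are then built as before, and they do not depend on the operator. We normalize $\ell(P)=w(P)=1$.

\subsection*{Step 1. Potentials}
Write the kernel of $\nabla(-\Delta)^{-1}$ as $\Gamma_\infty+\sum_{j\ge0}\Gamma_j$, where $\Gamma_\infty$ is smooth and $\Gamma_j$ is a smooth dyadic piece supported where $|x|\approx2^{-j}$. Let $h$ be supported in $10P$. With $B=B(x,C2^{-j})$,
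\begin{equation}\label{eq:pot}
|\Gamma_j*h(x)|+2^{-j}|\nabla\Gamma_j*h(x)|\lesssim2^{-j}\av w_B^{1/2}\Big(\frac1{w(B)}\int_B|w^{-1/2}h|^2dw\Big)^{1/2}.
\end{equation}
By \eqref{eq:A1} we have $\av w_B\lesssim w(x)$, and $w(B)\gtrsim2^{-jn}$ if $B$ meets $10P$. Therefore
\begin{equation}\label{eq:gain}
\|\Gamma_j*h\|_{(r_1)}\lesssim2^{-j}2^{jn(1/r-1/r_1)}\|h\|_{(r)}\qquad(2\le r\le r_1\le\infty).
\end{equation}
For $v\in\dom H+\CC$ and a cut-off $\eta$ supported in the interior of $10P$, define $v_1,v_0\in L^2$ by
\begin{equation}\label{eq:rep}
\nabla(\eta v)=\sum_{j\ge0}L_A^{-1}\big(\Gamma_j*(\eta Hv)\big)+v_1,\qquad\eta v=-\sum_{j\ge0}\Gamma_j*(\eta\nabla v)+v_0.
\end{equation}
We have $L_A\nabla(\eta v)=\nabla(-\Delta)^{-1}H(\eta v)$. So $L_Av_1$ and $v_0$ are sums of convolutions with $\Gamma_\infty$ and of potentials of distributions supported in $\operatorname{supp}\nabla\eta$. They are smooth in the interior of $\{\eta=1\}$. Their bounds are controlled by the $L^2$ norms of $v$, $\nabla v$ and $Hv$ on $\operatorname{supp}\eta$. By Theorem \ref{thm:schauder}, $|v_0|+|v_1|\lesssim w^{1/2}$ locally in that interior.

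\subsection*{Step 2. Regular maps}
Let $\partial$ be either $1$ or $\nabla$. Let $\mathcal V_\partial(P)$ be the closure in $L^2(10P)$ of the set of tuples
\[
(\partial u,Hu,\dots,H^{n+1}u)|_{10P},\qquad u\in\dom H^{n+1}.
\]
We claim that the map that sends a tuple to its first component, restricted to $2P$, is regular.

Take a tuple of norm one. If $\partial=\nabla$, subtract from $u$ its mean on $10P$. By the inequalities of Poincar\'e and Caccioppoli, $u,Hu,\dots,H^nu$ are bounded in $W^{1,2}$ on compact subsets of the interior of $10P$. Suppose that $v$ is one of these functions and that $Hv$ is locally bounded in the norm $\|\cdot\|_{(r)}$, where $2\le r<\infty$. By \eqref{eq:rep} and \eqref{eq:gain}, so is $\nabla v$, and then $v$ is locally bounded in $\|\cdot\|_{(r_1)}$ whenever $0\le1/r-1/r_1\le1/(2n)$. Starting from $H^{n+1}u\in L^2$ and repeating this, we find that $Hu$ and $\nabla u$ are locally bounded in $\|\cdot\|_{(r)}$ for every finite $r\ge2$.

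Fix $r\ge2$ with $1-n/r>\alpha$, and use \eqref{eq:rep} with $v=u$ and $\eta=1$ on $9P$. The remainders $v_0,v_1$ are covered by \eqref{eq:coord}. Let $u_j$ be the $j$-th term of either sum, and let $I\in\cD_j$ with $2I\cap2P\ne\emptyset$. We have $\|u_j\|_{(r)}\lesssim2^{-j}$. Using H\"older's inequality and \eqref{eq:A1} for the tail, and \eqref{eq:pot} for the Lipschitz seminorm, we get
\[
\|u_j\|_I\lesssim2^{-j(1-n/r)}\av w_I^{1/2}.
\]
By \eqref{eq:coord}, $u_j=\cE c^I$ on $2I$ with $\|c^I\|_{\cX(I)}\lesssim2^{-j(1-n/r)}$. Hence $\sum_I\Psi_Ic^I$ represents $u_j$ on $2P$, and its norm in $\cX(P)$ is $O(2^{-j(1-n/r-\alpha)})$. We sum over $j$. All operations are linear in the tuple, so the claim follows by density.

\subsection*{Step 3. Factorization}
Write the operator as $R=\partial\psi(H)$, where $\psi$ is $\varphi$ or $z^{-1/2}$. Let $P,P'$ be separated, and let $\mathcal V'$ be the space $\mathcal V_1(P')$ formed with $H^*$. Put
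\[
\psi_\eps(z)=\psi(z)\,z(z+\eps)^{-1}(1+\eps z)^{-2n-3}.
\]
For $\mathbf f=(f_0,\dots,f_{n+1})$ supported in $10P'$, let $\mathbf M_\eps\mathbf f$ be the tuple of the function $u=\sum_lH^l\psi_\eps(H)f_l$. By construction, the range of $\mathbf M_\eps$ lies in $\mathcal V_\partial(P)$, and the range of $\mathbf M_\eps^*$ lies in $\mathcal V'$.

The entries of $\mathbf M_\eps$ are bounded uniformly in $\eps$. The first entry $\one_{10P}\partial\psi_\eps(H)\one_{10P'}$ converges strongly to $\one_{10P}R\one_{10P'}$. For $1\le k\le2n+2$, the Cauchy integral formula and \eqref{eq:gaffney} give a uniform bound for $\one_{11P}H^k\psi_\eps(H)\one_{10P'}$. The remaining entries, which contain a gradient, are then bounded by Caccioppoli's inequality.

Let $\mathbf M$ be a weak limit point as $\eps\to0$, and let $U,V$ be the regular maps of Step 2 on $\mathcal V_\partial(P)$ and $\mathcal V'$. Then $\one_{2P}R\one_{2P'}=(U\mathbf M)V^*$, as required.
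\end{proof}

\section{Application to parabolic and fractional equations}\label{sec:appl}

\subsection{Parabolic systems}
We give $\RR^{1+n}$ the exponents $(2,1,\dots,1)$. Let $A(t,x)$ be a bounded measurable complex matrix that acts on gradients of $\CC^m$-valued functions and satisfies \eqref{eq:ell}. Consider
\begin{equation}\label{eq:par}
\partial_tu-\dv A\nabla u=\dv F.
\end{equation}

\begin{corollary}
The solution operator $F\mapsto\nabla u$ of \eqref{eq:par} on $L^2(\RR^{1+n})$ has the form \eqref{eq:main}. Moreover, there are $w\in A_1$ and a frame $\cE$ with $\|\cE\|^2\lesssim w$ that have the following property. If $B$ is a parabolic ball of radius $r$ and $u$ is a weak solution with $F=0$ in a neighborhood of $30B$, then $\nabla u=\cE c$ on $B$, where
\[
\sup_B|c|+r^\alpha[c]_{\alpha,B}\lesssim w(B)^{-1/2}\big(\|\nabla u\|_{L^2(30B)}+r^{-1}\|u\|_{L^2(30B)}\big).
\]
\end{corollary}

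\begin{proof}
For a large constant $\mu$ we have $\|A-\mu\|_\infty<\mu$ in operator norm. The singular integral $T$ with symbol $\xi\otimes\xi/(i\tau+\mu|\xi|^2)$ has norm $1/\mu$. So $L=1+T(A-\mu)$ is invertible. The equation reads $L\nabla u=-TF$, and Theorem \ref{thm:main} applies to $-L^{-1}T$.

For a local solution, take a cut-off $\eta$ supported in $30B$ and equal to $1$ on $25B$. Then
\[
L\nabla(\eta u)=\nabla(\partial_t-\mu\Delta)^{-1}\big(u\,\partial_t\eta-A\nabla u\cdot\nabla\eta-\dv A(u\otimes\nabla\eta)\big).
\]
The source vanishes in the interior of $25B$, and the heat kernel is smooth away from the origin. Hence the right-hand side is Lipschitz on $20B$ with the required bound. We apply Theorem \ref{thm:schauder} to $\nabla(\eta u)$.
\end{proof}

Omitting the time variable gives the same statement for elliptic systems.

\subsection{The fractional divergence form equation}
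Let $n\ge2$ and $0<s<1$, and let $\nabla^s$ be the Riesz fractional gradient, with symbol $i\xi/|\xi|^{1-s}$. For a bounded measurable matrix $A$ with \eqref{eq:ell}, the equation of \cite{SS} is
\begin{equation}\label{eq:frac}
(\nabla^s)^*(A\nabla^su)=(\nabla^s)^*F+f,
\end{equation}
where $u\in H^s(\RR^n)$, $F\in L^2$ and $f\in L^{2n/(n+2s)}$. Estimates in $L^p$ for coefficients in $VMO$ are in \cite{SSS}. For measurable coefficients, \cite{ABES1} gives $\nabla^su\in L^{2+\eps}_{loc}$ when the data are slightly more integrable, and the Kato square root property was recently proved in \cite{Ha}.

\begin{corollary}
There are $w\in A_1$ and a frame $\cE$ with $\|\cE\|^2\lesssim w$, both independent of $s$, that have the following property. If $u$ is a weak solution of \eqref{eq:frac} and $F,f$ vanish on $30B$, where $B$ has radius $r$, then $\nabla^su=\cE c$ on $B$, with
\[
\sup_B|c|+r^\alpha[c]_{\alpha,B}\lesssim_s\av w_B^{-1/2}\Big(a_{\nabla^su}(B)+a_F(B)+r^s\sum_{j\ge0}2^{-j(1-s)}\fint_{2^jB}|f|\Big).
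\]
For $f=0$, the map $F\mapsto\nabla^su$ is given by an operator of the form \eqref{eq:main} that does not depend on $s$.
\end{corollary}

\begin{proof}
We have $\Pi=\nabla^s(-\Delta)^{-s}(\nabla^s)^*$ and $\Pi\nabla^su=\nabla^su$. With $L_A$ as in \eqref{eq:LA}, the equation therefore gives
\[
L_A\nabla^su=\Pi F+\nabla^s(-\Delta)^{-s}f.
\]
The kernel of $\nabla^s(-\Delta)^{-s}$ is smooth away from the origin and homogeneous of degree $s-n$. Together with \eqref{eq:tail}, this bounds $r\Lip_{20B}(L_A\nabla^su)$ by the last two terms in the bracket. We apply Theorem \ref{thm:schauder} to $L_A$ and Theorem \ref{thm:main} to $L_A^{-1}\Pi$.
\end{proof}

\end{document}
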